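\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linktocpage]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title[Stability of the Riemannian Penrose inequality]{Quantitative stability of the Riemannian Penrose inequality in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Riemannian Penrose inequality is stable in every dimension $n\geq3$. Suppose that an asymptotically flat manifold with nonnegative scalar curvature has Penrose deficit at most $\delta$. Then a region containing its end is $\varepsilon$-close in $C^0$ to the Schwarzschild exterior with an $\varepsilon$-collar of the horizon and a set $Z$ removed, where $|\partial Z|\leq C(n)(\delta/\varepsilon^3)^{\frac{n-1}{n-2}}$. The power of $\delta$ is optimal. As $\delta\to0$, suitable regions converge to the Schwarzschild exterior in the pointed measured Gromov-Hausdorff topology. The manifold need not be spin and the horizon need not be connected.
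\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M^n,g)$, $n\geq3$, be a smooth connected orientable complete Riemannian manifold with one end. It is asymptotically flat (AF) if the end has coordinates in which $g_{ab}-\delta_{ab}\in C^{2,\alpha}_{-\sigma}$ for some $\sigma>\frac{n-2}2$, and the scalar curvature $R_g$ is integrable. With $\omega$ the area of the unit sphere in $\R^n$, its ADM mass is
$$
m(g)=\lim_{r\to\infty}\frac1{2(n-1)\omega}\int_{|x|=r}(\partial_ag_{ab}-\partial_bg_{aa})\frac{x^b}{r}\,dA .
$$
We call $(M,g)$ \emph{admissible} if in addition $R_g\geq0$ and $\partial M$ is compact and nonempty, with mean curvature $H\leq0$ for the normal pointing into $M$. A compact set is \emph{separating} if it meets every path from $\partial M$ to infinity. Let $A(g)$ be the infimum of the areas of separating sets, or equivalently of smooth separating hypersurfaces. If $\partial M$ is an outer-minimizing minimal hypersurface, then $A(g)$ is its area.

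Put $\kappa=\frac{n-1}{n-2}$. The model is the Schwarzschild exterior
$$
M_S=\{x\in\R^n:|x|\geq1\},\qquad g_S=(1+|x|^{2-n})^{\frac4{n-2}}g_E,
$$
which has mass $2$ and horizon area $A_S=4^\kappa\omega$. In terms of the scale invariant ratio
$$
\cP(g)=\frac{m(g)}2\left(\frac{A_S}{A(g)}\right)^{1/\kappa},
$$
the Riemannian Penrose inequality reads as follows.

\begin{thm}\label{penrose}
Every admissible manifold satisfies $\cP(g)\geq1$.
\end{thm}

In dimension three this is due to Huisken-Ilmanen \cite{HI01} for a connected horizon and to Bray \cite{Bra01} in general. Bray-Lee \cite{BL09} extended Bray's conformal flow to $n\leq7$, and Bi-Zhu \cite{BZ26} recently extended it to all dimensions. Equality forces the region outside the outermost horizon to be a Schwarzschild exterior. This raises the following problem.

\begin{ques}\label{question}
If $\cP(g)$ is close to $1$, is an exterior part of $(M,g)$ close to a Schwarzschild exterior, and at what rate?
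\end{ques}

Lee-Sormani \cite{LS12} answered this in rotational symmetry and posed the general problem. Their examples show that a long neck may form next to the horizon, and by Mantoulidis-Schoen \cite{MS15} the horizon itself can be far from round. Thin wells and small additional black holes can also appear anywhere. So a part of $M$ has to be discarded. Allen \cite{All18} obtained an $L^2$ stability result for regions foliated by a uniformly controlled inverse mean curvature flow.

For the positive mass theorem, Dong \cite{Don22} found a way to select the discarded part. The mass inequality of \cite{BKKS22} bounds the Hessians of harmonic coordinates. The co-area formula, applied to the defect of their Gram matrix, then yields a regular subregion with small boundary area on which the coordinates are almost isometric. Dong-Song \cite{DS25} developed this into a proof of the stability conjecture of Huisken-Ilmanen. Dong \cite{Don24} combined it with Bray's flow to answer the qualitative part of Question \ref{question} in dimension three, and this is the closest earlier work. Recently Wang-Zhang \cite{WZ26} proved the stability of the positive mass theorem in all dimensions, using minimal graphs as coordinates. To our knowledge, Question \ref{question} has remained open for every $n\geq4$, and the optimal rate was not known for $n=3$.

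Our main result is the following.

\begin{thm}\label{main}
For each $n\geq3$ there is $C=C(n)$ with the following property. Let $0<\varepsilon\leq1/C$ and $0<\delta\leq\varepsilon^3/C$, and let $(M^n,g)$ be admissible with $A(g)=A_S$ and $\cP(g)\leq1+\delta$. Then there are a bounded open set $Z\subset\R^n$ with smooth boundary and a smooth embedding
$$
\Psi:\{|x|\geq1+\varepsilon\}\setminus Z\to M,
$$
taking a neighborhood of infinity onto a neighborhood of infinity, such that
$$
|\Psi^*g-g_S|_{g_S}\leq\varepsilon,\qquad |\partial Z|\leq C\left(\frac{\delta}{\varepsilon^3}\right)^{\frac{n-1}{n-2}}.
$$
\end{thm}

\begin{rmk}
The power of $\delta$ cannot be improved, by Proposition \ref{sharp}. We make no such claim for the power of $\varepsilon$.
\end{rmk}

After a further excision, distances converge as well.

\begin{thm}\label{main-GH}
Let $(M_i^n,g_i)$ be admissible with $A(g_i)=A_S$ and $\cP(g_i)\to1$. Then there are connected open sets $E_i\subset M_i$ containing the ends, with
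$$
\partial E_i=\Sigma_i\cup\Sigma_i',\qquad \cH^{n-1}_{g_i}(\Sigma_i)\to A_S,\qquad\cH^{n-1}_{g_i}(\Sigma_i')\to0,
$$
such that, for suitable base points, $E_i$ with its induced length metric and its volume measure converges to $(M_S,g_S)$ in the pointed measured Gromov-Hausdorff topology.
\end{thm}

We now describe the proof. As in \cite{Don24}, a small conformal change makes the capacity of the boundary almost equal to the mass. We do this in Section \ref{reduction} with a discrete form of Bray's flow in which all boundaries are smooth, even for $n\geq8$. Doubling and closing one end then gives a manifold of small mass, which has a regular subregion in the sense of \cite{Don22}. In Section \ref{regular} we construct one whose complement has small capacity.

The main difficulty is to recover the original metric. It is determined by a Green function $G$ whose pole may lie in the discarded set, so the flux of $G$ could enter the regular subregion at many places. We use the fact that the reflection of the double is an almost conformal map in the new coordinates, with a power of $G$ as its conformal factor. In Section \ref{reflection} we show that this map converges to a M\"obius transformation, which identifies $G$. The remaining flux may come from small black holes far away, which the mass of the closed-up double does not detect. In Section \ref{linear} we bound it linearly, by a cancellation between the first order terms of the area and of the flux, and prove Theorem \ref{main}. Section \ref{GH} contains the proof of Theorem \ref{main-GH}.

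Theorem \ref{penrose} is not assumed, since the argument also proves it. The two results that we take from recent preprints are Theorem \ref{pmt} for $n\geq8$ and Theorem \ref{graph}.

\subsection*{Notations}
Unless stated otherwise, $C$ is a constant depending only on $n$ that may change between lines. We write $2^*=\frac{2n}{n-2}$, $B_L=\{|x|<L\}$ and $\cA_j=\{1/j<|x|<j\}$. For a domain or a hypersurface in $\R^n$, $|\cdot|$ is its Euclidean volume or area.

\section{Preliminaries}

\subsection{Mass and minimal graphs}
The positive mass theorem is due to Schoen-Yau for $n\leq7$ \cite{SY79,Sch89}. For general $n$ we refer to Brendle-Wang \cite{BW26}, in the form stated in \cite[Theorem 2.1]{WZ26}.

\begin{thm}\label{pmt}
An AF manifold without boundary and with $R_g\geq0$ has $m(g)\geq0$.
\end{thm}

An end is harmonically flat if $g=U^{4/(n-2)}g_E$ near infinity, where $U$ is Euclidean harmonic and tends to $1$.

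\begin{thm}[{\cite[Theorem 3.1 and Lemma 3.3]{WZ26}}]\label{graph}
There is $\lambda_0(n)>0$ such that every AF manifold without boundary and with a harmonically flat end of mass $m$ carries smooth solutions $f^1,\dots,f^n$ of $\dv\big(\nabla f/\sqrt{1+|\nabla f|^2}\big)=0$ satisfying, in the end,
$$
f^a=\lambda_0x^a+w^a+O_{3,\alpha}(|x|^{2-n+1/4}),\qquad|\partial^jw^a|\leq C(n,j)|m||x|^{3-n-j}.
$$
\end{thm}

For such an $f$, put $\bar g=g+df^2$, $\eta=(1+|\nabla f|^2)^{-1/2}$ and $\tilde g=\eta^{2/(n-1)}\bar g$. The identity of Schoen-Yau \cite{SY81}, in the form of \cite[Section 4]{WZ26}, is
\begin{equation}\label{SY}
R_{\tilde g}=\eta^{-\frac2{n-1}}\Big(R_g+\eta^2|\nabla^2f|_{\bar g}^2+\tfrac n{n-1}|d\log\eta|^2_{\bar g}\Big).
\end{equation}

\subsection{Capacity and the double}\label{double}
The potential of an admissible manifold is the harmonic function $v$ that equals $1$ on $\partial M$ and tends to $0$ at infinity. The capacity is
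$$
c(g)=\frac1{(n-2)\omega}\int_M|\nabla v|^2 .
$$
For $s>-1$, the metric $(1+sv)^{4/(n-2)}g$ has mass $m(g)+2s\,c(g)$.

We call an admissible manifold \emph{symmetric} if its end is harmonically flat and its metric extends smoothly by reflection to the double. The next lemma follows from mollification at a corner \cite{Mia02} and the density of harmonically flat ends. Both constructions commute with the reflection; see also \cite[Sections 2 and 6]{Bra01} and \cite{BL09}.

\begin{lem}\label{approx}
If $(M,g)$ is admissible and $\eta>0$, then $M$ has a symmetric metric $g'$ with $e^{-\eta}g\leq g'\leq e^\eta g$ and $|m(g')-m(g)|<\eta$.
\end{lem}

We recall the construction of Bunting and Masood-ul-Alam \cite{BM87}, as used in \cite{Bra01}. Let $(M,g)$ be symmetric, with double $N$ and reflection $\iota$. Let $\phi$ be the harmonic function on $N$ that equals $1-v/2$ on $M$, so that $\phi\circ\iota=1-\phi$. The metric $\hat g=\phi^{4/(n-2)}g$ extends smoothly to $\hat N=N\cup\{o\}$, where the point $o$ closes the second end. It has a harmonically flat end, $R_{\hat g}\geq0$, and mass $m(g)-c(g)$. By Theorem \ref{pmt} and Lemma \ref{approx}, we obtain Bray's inequality $c(g)\leq m(g)$ for all admissible manifolds.

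The function $G=1/\phi-1$ is $\hat g$-harmonic on $N$ and has a pole at $o$. It satisfies
\begin{equation}\label{G}
g=(1+G)^{\frac4{n-2}}\hat g,\qquad\iota^*\hat g=G^{\frac4{n-2}}\hat g,\qquad G\circ\iota=1/G .
\end{equation}
Moreover $M=\{G\leq1\}$, and $\iota$ fixes $\{G=1\}$ pointwise. For $K>0$ put $G_K=\min(G,K)$. Then $-\Delta_{\hat g}G_K=(n-2)\omega\,\nu_K$, where $\nu_K$ is a positive measure on $\{G=K\}$ of total mass $c(g)/2$. Thus, for a Lipschitz function $f$ on $\hat N$ with finite energy and a limit at infinity,
\begin{equation}\label{flux}
\int_{\hat N}\langle\nabla G_K,\nabla f\rangle_{\hat g}\,dV_{\hat g}=(n-2)\omega\int\big(f-f(\infty)\big)\,d\nu_K .
\end{equation}
In particular,
\begin{equation}\label{energyG}
\int_{\hat N}|\nabla G_K|_{\hat g}^2\,dV_{\hat g}=\tfrac12(n-2)\omega\,c(g)K .
\end{equation}
Finally, a compact set separating the two ends of $N$ has $g$-area at least $A(g)$. Indeed, a path from $\partial M$ to infinity doubles to a path joining the ends, so the projection of the set to $M$ is separating.

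\subsection{Level sets and conformal maps in $\R^n$}
We use the following form of the level selection in \cite{Don22,DS25}.

\begin{lem}\label{coarea}
If $w$ is Lipschitz on $\R^n$ and tends to $0$ at infinity, then for all $a>0$,
$$
\frac2a\int_{a/2}^a\cH^{n-1}(\{w=t\})\,dt\leq C\Big(a^{-2}\int|\nabla w|^2\Big)^\kappa .
$$
\end{lem}
\begin{proof}
By the co-area formula, the integral on the left is at most $\|\nabla w\|_2|\{w>a/2\}|^{1/2}$. The Sobolev inequality gives $|\{w>a/2\}|\leq C(\|\nabla w\|_2/a)^{2^*}$.
\end{proof}

We also need Liouville's theorem in the form of Reshetnyak \cite{Res67}, and its quantitative version due to Faraco-Zhong \cite{FZ05}.

\begin{thm}\label{liouville}
Let $D'\Subset D\subset\R^n$ be bounded domains, $n\geq3$, and let $E=\{\lambda O:\Lambda^{-1}\leq\lambda\leq\Lambda,\ O\in SO(n)\}$. Let $T\in W^{1,2}(D,\R^n)$.
\begin{enumerate}
\item If $dT\in E$ almost everywhere, then $T$ is a M\"obius transformation.
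\item There is a M\"obius transformation $T'$ with
$$
\int_{D'}|dT-dT'|^2\leq C(D,D',\Lambda)\int_D\dist^2(dT,E).
$$
\end{enumerate}
\end{thm}

\section{The regular subregion}\label{regular}

In this section $(M,g)$ is symmetric. The Hessian estimate below is that of Wang-Zhang. We derive it again because we need a bound on the capacity of the discarded set, which does not follow from a bound on its boundary area.

\begin{prop}\label{coords}
Let $\mu>0$ and $m(g)-c(g)\leq\mu$. There are an open set $\Omega\subset N$ and a smooth embedding $\Phi:\Omega\to\R^n$ taking a neighborhood of infinity of $M$ onto one of $\R^n$, with the following properties. Identify $\Omega$ with its image and put $h=\hat g-g_E$.
\begin{enumerate}
\item $|h|\leq\frac12$, and $|h|+|x||\partial h|=O(|x|^{2-n})$ at infinity.
\item $\|h\|^2_{L^{2^*}(\Omega)}+\int_\Omega(|\partial h|^2+R_{\hat g})\leq C\mu$.
\item There is a Lipschitz function $0\leq\chi\leq1$ supported in $\Omega$ and equal to $1$ near infinity, with $\int|\nabla\chi|^2\leq C\mu$ and $|\{x\in\R^n:\chi<1\}|\leq C\mu^{n/(n-2)}$.
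\end{enumerate}
\end{prop}

Here and below, a function supported in $\Omega$ is extended by zero both to $\hat N$ and to $\R^n$.

\begin{proof}
Apply Theorem \ref{graph} to $(\hat N,\hat g)$, and let $\tilde g_a$ be the metric associated with $f^a$ in (\ref{SY}). After a fixed linear change of coordinates it is AF, and $|\partial\tilde g_a|\leq(C\mu+o(1))|x|^{1-n}$. Hence $m(\tilde g_a)\leq C\mu$. Since $R_{\tilde g_a}\geq0$, there is a function $0<\varphi_a\leq1$ tending to $1$ such that $\varphi_a^{4/(n-2)}\tilde g_a$ is scalar flat. Theorem \ref{pmt} for this metric gives
\begin{equation}\label{massineq}
\int_{\hat N}\Big(\tfrac{4(n-1)}{n-2}|\nabla\varphi_a|^2_{\tilde g_a}+R_{\tilde g_a}\varphi_a^2\Big)dV_{\tilde g_a}\leq2(n-1)\omega\,m(\tilde g_a)\leq C\mu .
\end{equation}
Put $\Phi=(f^1,\dots,f^n)/\lambda_0$ and
$$
q=\sum_{a,b}|\langle\nabla\Phi^a,\nabla\Phi^b\rangle_{\hat g}-\delta_{ab}|+\sum_a(1-\varphi_a).
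$$
On $\{q<\frac14\}$ the map $\Phi$ is a local diffeomorphism, and all the metrics involved are uniformly comparable. So (\ref{SY}) and (\ref{massineq}) give
\begin{equation}\label{hess}
\int_{\{q<1/4\}}\big(|\nabla^2\Phi|^2+|\nabla q|^2+R_{\hat g}\big)\leq C\mu .
\end{equation}
Let $\chi_0$ be the product of $\min(1,(2-10q)_+)$ and a function with values in $[0,1]$ that vanishes near $o$, equals $1$ outside a small ball, and has energy at most $\mu$. Then $\int|\nabla\chi_0|^2\leq C\mu$.

To make $\Phi$ injective, define on $\R^n$
$$
\Theta(y)=\Big(\sum_{\Phi(p)=y}\chi_0(p)^2\Big)^{1/2}.
$$
Since $\Phi$ is proper, $\Theta$ is locally the norm of a finite vector of Lipschitz functions, one for each inverse branch. The Cauchy-Schwarz inequality and the area formula give $\int|\nabla\Theta|^2\leq C\mu$. The asymptotics show that $\Phi$ is one-to-one over a neighborhood of infinity, so $\Theta=1$ there. Put
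$$
\chi_1=(2\chi_0^2-\Theta^2\circ\Phi)_+ .
$$
Then $\chi_1\leq1$, with equality near infinity. At most one point in a fiber of $\Phi$ contributes more than half of $\Theta^2$, so $\Phi$ is injective on $\{\chi_1>0\}$. On this set $\Theta^2\circ\Phi<2$, and therefore $\int|\nabla\chi_1|^2\leq C\mu$.

In the coordinates $\Phi$ we have $|\partial h|\leq C|\nabla^2\Phi|$. By (\ref{hess}) and the Sobolev inequality in $\R^n$, both $1-\chi_1$ and $\chi_1h$ have $L^{2^*}$ norm at most $C\sqrt\mu$. Take $\Omega=\{\chi_1>\frac14\}$ and $\chi=\min(1,(4\chi_1-2)_+)$.
\end{proof}

Let $\cP_*\leq1$ be the infimum of $\cP$ over all admissible $n$-manifolds.

\begin{lem}\label{crude}
$\cP_*>0$.
\end{lem}
\begin{proof}
By Lemma \ref{approx} it suffices to consider symmetric manifolds. Apply Proposition \ref{coords} with $\mu=m(g)$, and put
\begin{equation}\label{u}
u=1-\chi+\chi G_1 .
\end{equation}
By (\ref{energyG}), $\int|\nabla u|^2\leq Cm(g)$. For $0<t<1$ the set $\{u=t\}$ is separating and lies in $\Omega\cap\{G<1\}$, where $g\leq Cg_E$. Lemma \ref{coarea} gives $A(g)\leq Cm(g)^\kappa$.
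\end{proof}

\section{Reduction to almost maximal capacity}\label{reduction}

Area minimizers can be singular when $n\geq8$. We avoid this by enclosing an almost minimizer in a smooth hypersurface, with a smoothing argument of the kind used by Gromov \cite{Gro14}. We write $P$ for the perimeter in the interior of $M$.

\begin{lem}\label{enclose}
Let $(M,g)$ be admissible with $H<0$, and let $\eta>0$. There are a compact set $F$ containing a collar of $\partial M$, and a region $M'\subset M\setminus F$ with $(M',g)$ admissible, such that $P(F)\leq A(g)+\eta$ and
\begin{equation}\label{outer}
P(F;U)\leq P(U)+\mathrm{Vol}(U)\quad\text{for all open }U\Subset M\setminus\partial M .
\end{equation}
\end{lem}
\begin{proof}
For small $\lambda\in(0,1)$, minimize $P(F)+\lambda\mathrm{Vol}(F)$ among bounded sets containing a collar of $\partial M$. The hypersurfaces parallel and close to $\partial M$ have $H<-\lambda$, and large coordinate spheres have $H>0$. Both are barriers, so a compact minimizer $F$ exists, and the regular part of its boundary in the interior of $M$ has $H=-\lambda$. As $\lambda\to0$ we have $P(F)\to A(g)$. Comparison with $F\cup U$ gives (\ref{outer}).

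Let $d=\dist(\cdot,F)$, and let $y$ lie in $X=\{d_0/2\leq d\leq d_0\}$, where $d_0$ is small. A point $p\in F$ nearest to $y$ is a regular boundary point, since its tangent cones are minimizing and lie in a half-space. Bend $\partial F$ slightly into $F$ near $p$, keeping $p$ fixed, so that $y$ is not a focal point. The distance $d_y$ from the bent piece is smooth near $y$, and $d_y\geq d$ with equality at $y$. By Riccati comparison, $\Delta d_y\leq-\lambda/2$ and $\nabla^2d_y\leq C_0g$ at $y$, with $C_0$ independent of $y\in X$.

Let $\Lambda=nC_0+1$. Write a unit vector at $y$ as $e=\cos\alpha\,\nabla d_y+\sin\alpha\,e'$, with $e'\perp\nabla d_y$ a unit vector. The trace of $\nabla^2d_y-\Lambda\,dd_y\otimes dd_y$ on $e^\perp$ is
$$
\cos^2\alpha\,\Delta d_y+\sin^2\alpha\,\big(\Delta d_y-\nabla^2d_y(e',e')-\Lambda\big)<0 .
$$
So $\rho=-e^{-\Lambda d}$ has at each $y\in X$ a smooth upper support function whose Hessian has negative trace on every hyperplane. This property is open, and regularized minima preserve it.

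Add to each support function a small multiple of $\dist^2(\cdot,y)$ and subtract a much smaller constant. The result is below $\rho$ near $y$ and above $\rho$ near the boundary of a small ball about $y$. Finitely many of the sets on which these functions are below $\rho$ cover $X$. The regularized minimum of the corresponding functions is smooth near $X$, is as close to $\rho$ as we wish, and has the same Hessian property. One of its regular level sets lies in the interior of $X$, encloses $F$, and has $H<0$. Let $M'$ be the closure of the unbounded component of its complement.
\end{proof}

\begin{prop}\label{flow}
Let $t,\theta\in(0,1]$, and let $(M,g)$ be admissible with $\cP(g)<e^{2\theta t}\cP_*$. Then there is an admissible manifold $(M',g')$, with $M'\subset M$ containing the end, such that
$$
g\leq g'\leq e^{\frac{4t}{n-2}}g,\qquad m(g)\leq m(g')\leq e^{2t}m(g),
$$
$$
\cP(g')<e^{2\theta t}\cP_*,\qquad c(g')>(1-\theta)m(g').
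$$
\end{prop}
\begin{proof}
Let $s=t/J$ for a large integer $J$, and let $(M_0,g_0)=(M,g)$. Suppose that $(M_k,g_k)$ is admissible, with potential $v_k$ and invariants $m_k,c_k,A_k$. Put $g_{k+1}=(1+sv_k)^{4/(n-2)}g_k$. Then $(M_k,g_{k+1})$ is admissible, and $H<0$ by the Hopf lemma. Lemma \ref{enclose} with $\eta=s^2$ gives a set $F_k$ and the next region $M_{k+1}$. We have
\begin{equation}\label{mk}
m_{k+1}=m_k+2sc_k\leq(1+2s)m_k .
\end{equation}
So the first two assertions hold for every $g_k$ with $k\leq J$. In the rest of this proof, $C$ may depend on $(M,g)$ but not on $s$ or $k$. The $A_k$ increase, and they are bounded by Lemma \ref{crude}. Also
\begin{equation}\label{Ak}
A_{k+1}+s^2\geq P_{g_{k+1}}(F_k)\geq(1+2\kappa s)A_k-2\kappa s\int_{\partial F_k}(1-v_k)\,dA_{g_k}.
\end{equation}

To estimate the last integral, let $v_k'$ be the $g_k$-harmonic potential of $M_{k+1}$, extended by $1$ to $M_k$. Put $f=v_k'-v_k$ and $e_k=\int|\nabla f|_{g_k}^2dV_{g_k}$. Then $0\leq f\leq1$, $f=0$ on $\partial M_k$, and $f=1-v_k$ on $F_k$. Since $v_k$ is harmonic, $e_k$ is the difference of the energies of $v_k'$ and $v_k$. A conformal enlargement increases capacity, so $e_k\leq(n-2)\omega(c_{k+1}-c_k)$. Hence $\sum_{k<J}e_k\leq C$.

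Fix $\tau\in(0,1)$. Integrate (\ref{outer}) over the sets $U=\{f>a\}$ with $\tau<a<1$. Using the Sobolev inequality of $(M,g)$, we get
$$
\int_{\partial F_k}f\leq C\tau+C\int_{\{f>\tau\}}(|\nabla f|+1)\leq C\tau+C(\tau)e_k .
$$
Therefore $s\sum_{k<J}\int_{\partial F_k}(1-v_k)\leq C\tau+C(\tau)s$. As $\tau$ is arbitrary, the left side tends to $0$ as $s\to0$. By (\ref{Ak}), $A_j\geq A_0e^{2\kappa js-o(1)}$ uniformly for $j\leq J$.

Let $j$ be the first index below $J$ with $c_j>(1-\theta)m_j$, and let $j=J$ if there is none. By (\ref{mk}),
$$
\cP(M_j,g_j)\leq\cP(g)\,e^{-2\theta js+o(1)}.
$$
For small $s$ the case $j=J$ contradicts the definition of $\cP_*$. So we may take $(M',g')=(M_j,g_j)$.
\end{proof}

\section{Rigidity of the reflection}\label{reflection}

This section and the next prove the following proposition.

\begin{prop}\label{core}
There are $\mu_0(n),C(n)>0$ with the following property. Let $0<\mu\leq\mu_0$, and let $(M,g)$ be symmetric with
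\begin{equation}\label{hyp}
c(g)=2,\qquad m(g)\leq2+\mu,\qquad A(g)\geq A_S-\mu .
\end{equation}
Then $A(g)\leq A_S+C\mu$. Moreover, there are a Lipschitz function $w\geq0$ on $\R^n$ tending to $0$ at infinity, with $\int|\nabla w|^2\leq C\mu$, and a smooth embedding $\Psi$ of a neighborhood of $\{|x|\geq1,\ w\leq\frac12\}$ into $N$, such that on this set
$$
|\Psi^*g-g_S|+\big|G\circ\Psi-|x|^{2-n}\big|\leq C(w+\sqrt\mu).
$$
The map $\Psi$ takes a neighborhood of infinity onto a neighborhood of infinity of $M$.
\end{prop}

It suffices to take any sequence satisfying (\ref{hyp}) with $\mu=\mu_i\to0$, and to prove the conclusion along a subsequence with $C$ independent of $i$. We fix such a sequence, drop the index, and pass to subsequences freely. Until the proposition is proved, $C$ denotes a constant independent of $i$.

We use the coordinates of Proposition \ref{coords}, which we are free to translate. A \emph{cutoff} is a Lipschitz function $0\leq\chi\leq1$ supported in $\Omega$ and equal to $1$ near infinity, such that
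$$
\int|\nabla\chi|^2+|\{x\in\R^n:\chi<1\}|\leq C\mu .
$$
Cutoffs exist, and a product of two cutoffs is a cutoff. The first lemma improves convergence in measure to a bound that is linear in $\mu$.

\begin{lem}\label{clean}
Let $\chi$ be a cutoff and $\beta$ a constant. Let $f\leq C$ be locally Lipschitz on $\Omega$, with $\{f>0\}$ bounded and $|\{f>0\}|\to0$. Suppose that
$$
|\nabla(f-\beta G)|\leq C+\gamma\quad\text{on }\{f>0,\ \chi>0\},\qquad\text{where }\int\gamma^2\leq C\mu .
$$
Then for large $i$ there is a cutoff supported in $\supp\chi\cap\{f\leq\frac12\}$.
\end{lem}
\begin{proof}
For $k\geq0$ put $f_k=(f-k)_+$ and $a(k)=|\{f>k,\ \chi=1\}|$. Testing $\Delta_{\hat g}(\beta G)=0$ with $\chi^2f_k$ gives
\begin{equation}\label{cacc0}
\int\chi^2|\nabla f_k|^2\leq C\int|\nabla\chi|^2+C\int_{\{f>k\}}\chi^2(1+\gamma^2)\leq C(\mu+a(k)).
\end{equation}
Suppose that $a(\frac14)\geq\mu$. The Sobolev inequality for $\chi f_k$ then yields
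$$
a(k')\leq C(k'-k)^{-2^*}a(k)^{\frac n{n-2}},\qquad0\leq k<k'\leq\tfrac14 .
$$
Since $a(0)\to0$, the De Giorgi-Stampacchia iteration along $k_j=\frac14(1-2^{-j})$ gives $a(\frac14)=0$ for large $i$, a contradiction. So $a(\frac14)<\mu$. By (\ref{cacc0}), $\chi\,(1-4f_{1/4})_+$ is the required cutoff.
\end{proof}

By (\ref{energyG}), the gradient of $\chi G_K$ is bounded in $L^2(\R^n)$ for each $K$. So after any choice of translations, a subsequence of $G$ converges almost everywhere to a function $G_\infty:\R^n\to[0,\infty]$ with $\min(G_\infty,K)\in L^{2^*}$. We call $G_\infty$ a \emph{limit}. Apply (\ref{flux}) to $\chi\varphi$ with $\varphi\in C_c^\infty(\R^n)$. Since $\nabla\chi\to0$ and $h\to0$ in $L^2_{loc}$, for every cutoff we get
\begin{equation}\label{fluxlimit}
(n-2)\omega\,\chi\nu_K\rightharpoonup-\Delta\min(G_\infty,K)\quad\text{as measures on }\R^n .
\end{equation}
Let $T=\Phi\circ\iota\circ\Phi^{-1}$ on $\Omega\cap\iota\Omega$, and put $T=\infty$ on the rest of $\R^n$.

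\begin{lem}\label{mobius}
A nonzero limit has the form $G_\infty=(r/|x-x_0|)^{n-2}$ with $r>0$. Along a subsequence, $T\to T_\infty$ and $dT\to dT_\infty$ almost everywhere, for a M\"obius transformation $T_\infty$ with pole $x_0$.
\end{lem}
\begin{proof}
By (\ref{fluxlimit}), $\min(G_\infty,1)$ is superharmonic, so it has a positive lower bound on each ball. It is not harmonic, because it lies in $L^{2^*}$.

Fix $L$, and choose $K$ with $KG_\infty\geq3$ on $B_{2L}$. Let $0\leq\zeta\leq1$ be smooth, equal to $1$ on $B_L$ and supported in $B_{2L}$. Lemma \ref{clean} with $f=2\zeta-KG$ gives a cutoff $\chi_L$ such that $G>1/K$ on $D_L=\supp\chi_L\cap B_L$. By (\ref{G}), on $D_L\cap\iota D_L$ we have
\begin{equation}\label{conf}
K^{-1}<G<K,\qquad dT^t(I+h\circ T)\,dT=G^{\frac4{n-2}}(I+h).
\end{equation}
Hence $|dT|+|dT^{-1}|\leq C$ there, where constants may now depend on $L$. A change of variables gives
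\begin{equation}\label{reflected}
\int_{D_L\cap\iota D_L}\big(|\nabla(\chi_L\circ\iota)|^2+|h\circ T|^2+|\partial h|^2\circ T\big)\leq C\mu .
\end{equation}
The transformation law of the Christoffel symbols gives $|\partial^2T|\leq C(|\partial h|+|\partial h|\circ T+|\nabla G|)$, so $\partial^2T$ is bounded in $L^2(D_L\cap\iota D_L)$. On $D_L\cap\iota\Omega$ the map $T$ is injective and $|\det dT|$ is bounded below. Therefore
\begin{equation}\label{smallpre}
|\{x\in B_L:T(x)\neq\infty,\ \chi_L(x)\chi_L(T(x))<1\}|\leq C\mu .
\end{equation}

Let $\varphi\in C_c^\infty(B_L)$, with $\varphi(\infty)=0$. On $B_L$, the gradient of $\chi_L\cdot(\chi_L\varphi)\circ T$ is the sum of a bounded term and a term tending to $0$ in $L^2$. By (\ref{smallpre}), a subsequence of $\varphi\circ T$ converges almost everywhere on $B_L$ to a Lipschitz function. Apply this to a countable dense family of $\varphi$ that includes truncations of the coordinate functions, and let $L\to\infty$. We find that $T$ converges almost everywhere to a continuous map $T_\infty:\R^n\to\R^n\cup\{\infty\}$, which is locally Lipschitz on the open set $U=\{T_\infty\neq\infty\}$.

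We claim that $U\neq\emptyset$. Let $0\leq\zeta_L\leq1$ be smooth, equal to $1$ on $B_{L/2}$ and supported in $B_L$. Put
$$
\psi=\chi_L\zeta_L,\qquad\psi^*=\psi\circ\iota .
$$
If $U=\emptyset$, then $|\supp(\psi\psi^*)|\to0$, so $\nabla(\psi\psi^*)\to0$ in $L^2$ by (\ref{reflected}). Since $\psi^*=\psi$ on $\{G=1\}$, (\ref{flux}) gives
$$
(n-2)\omega\int\psi^2\,d\nu_1=\int\langle\nabla G_1,\nabla(\psi\psi^*)\rangle_{\hat g}\,dV_{\hat g}\to0 .
$$
For large $L$ this contradicts (\ref{fluxlimit}) for the cutoff $\chi_L^2$, and the claim follows.

Let $B\Subset U$ be a ball, and take $L$ large. Then $\psi\psi^*\to1$ in $W^{1,2}(B)$, and $\psi\psi^*dT$ is bounded in $W^{1,2}(B)$. So $dT\to dT_\infty$ almost everywhere along a subsequence, and $dT_\infty\in W^{1,2}(B)$. By (\ref{conf}),
$$
dT_\infty^t\,dT_\infty=G_\infty^{\frac4{n-2}}I,\qquad K^{-1}\leq G_\infty\leq K\quad\text{on }B .
$$
The function $\det dT_\infty$ lies in $W^{1,2}(B)$ and stays away from $0$, so it has a constant sign. By Theorem \ref{liouville}, $T_\infty$ is a M\"obius transformation on each component of $U$. By continuity, a boundary point of a component is the pole of that transformation. Hence $U$ omits at most one point. Since $G_\infty$ is not a positive constant, $T_\infty$ has a pole $x_0$. Its conformal factor is then $r^2/|x-x_0|^2$ for some $r>0$.
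\end{proof}

We call $r$ the radius of the limit. So far we have not used the lower bound on $A(g)$.

\begin{lem}\label{radius}
After translations and along a subsequence, $G_\infty=|x|^{2-n}$.
\end{lem}
\begin{proof}
Suppose that limits of radii $r_1,\dots,r_J$ are centered at sequences $y^1,\dots,y^J$ whose mutual distances tend to infinity. Since $\nu_1$ has total mass $1$, (\ref{fluxlimit}) gives
\begin{equation}\label{sumr}
\textstyle\sum_jr_j^{n-2}\leq1 .
\end{equation}
Let $r_*\in[0,1]$ be the supremum of the radii over all translations and subsequences. By a diagonal argument it suffices to show that $r_*=1$.

Fix small $\eta,s>0$. By (\ref{sumr}), along some subsequence there is such a family, possibly empty, with all $r_j>\eta$, that cannot be enlarged along any further subsequence. Let $u$ be as in (\ref{u}). Tile $\R^n$ by unit cubes, and call a cube remote if its distance from every $y^j$ is at least $10$. Along a sequence of remote cubes, a limit either comes from some $y^j$ and is at most $\frac1{10}$ on the cube, or vanishes, or has radius at most $\eta$. So for large $i$, every remote cube $Q$ satisfies $|Q\cap\{u>\frac14\}|\leq C\eta^n$. The H\"older and Sobolev-Poincar\'e inequalities give
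$$
|Q\cap\{u>\tfrac12\}|\leq16\int_Q(u-\tfrac14)_+^2\leq C\eta^2\int_Q|\nabla u|^2 .
$$
Put $X=\{\chi=1,\ 1-s<G<1\}$. We sum over the remote cubes and use Lemma \ref{mobius} on the others. Since $\sum r_j^n\leq r_*^2$ and $h\to0$ in $L^{2^*}$,
$$
\limsup\mathrm{Vol}_{\hat g}(X)\leq\frac\omega n\big((1-s)^{-\frac n{n-2}}-1\big)r_*^2+C\eta^2 .
$$
The sets $\{u=t\}$ with $1-s<t<1$ are separating, and $dA_g\leq4^\kappa dA_{\hat g}$ on them. Also $\int_{\{\chi<1\}}|\nabla u|\to0$. The co-area formula and (\ref{energyG}) give
$$
sA(g)\leq4^\kappa\int_X|\nabla G|_{\hat g}\,dV_{\hat g}+o(1)\leq4^\kappa\big((n-2)\omega s\,\mathrm{Vol}_{\hat g}(X)\big)^{1/2}+o(1).
$$
Letting $i\to\infty$, then $\eta\to0$, and then $s\to0$, we get $A_S\leq4^\kappa\omega r_*=A_Sr_*$.
\end{proof}

\section{Linear estimates on the outer region}\label{linear}

We continue with the subsequence of Lemma \ref{radius}, and put $\Gamma=|x|^{2-n}$.

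\begin{lem}\label{annulus}
There are a constant $K\geq3$, a cutoff $\chi$, points $x_i\to0$ and numbers $r_i\to1$ such that $G<K$ on $\cA_6\cap\supp\chi$ and
$$
\int_{\cA_5}\chi^2\Big(G-\frac{r_i^{n-2}}{|x-x_i|^{n-2}}\Big)^2\leq C\mu .
$$
\end{lem}
\begin{proof}
We use the notation of the proof of Lemma \ref{mobius}. Choose $L\geq20$ with $T_\infty(\cA_7)\subset B_{L/4}$. Let $\psi^+$ equal $\psi^*$ where $\det dT$ has the sign of $\det dT_\infty$, and $0$ elsewhere. The sign is locally constant on $\Omega\cap\iota\Omega$, so $\psi^+$ is locally Lipschitz on $\Omega$. By Lemma \ref{mobius} and (\ref{smallpre}), $|\cA_7\cap\{\psi^+<1\}|\to0$.

Let $0\leq\zeta\leq1$ be smooth, equal to $1$ on $\cA_6$ and supported in $\cA_7$. By (\ref{reflected}), Lemma \ref{clean} applies to $f=\zeta-\psi^+$, with $\beta=0$ and the cutoff $\chi_L$. We obtain a cutoff $\chi$ such that $\cA_6\cap\supp\chi\subset D_L\cap\iota D_L$, and $\det dT$ has a fixed sign on this set.

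Put $\tilde T=\chi T+(1-\chi)T_\infty$ on $\cA_6$. Compose with a Euclidean reflection if the sign is negative. By (\ref{conf}) and (\ref{reflected}), $\int_{\cA_6}\dist^2(d\tilde T,E)\leq C\mu$ for a set $E$ as in Theorem \ref{liouville}. So there is a M\"obius transformation whose conformal factor $\lambda$ satisfies
$$
\int_{\cA_5\cap\{\chi=1\}}\big(G^{\frac2{n-2}}-\lambda\big)^2\leq C\mu .
$$
The function $1/\lambda$ is a polynomial of degree at most two, and it converges to $|x|^2$ in measure on $\cA_5$. Hence its coefficients converge, and $\lambda=r_i^2/|x-x_i|^2$ with $r_i\to1$ and $x_i\to0$. Both $G$ and $\lambda$ are bounded above and below on $\cA_5\cap\supp\chi$, so the lemma follows.
\end{proof}

Replace $\Phi$ by $(\Phi-x_i)/r_i$, and multiply $g$ and $\hat g$ by $r_i^{-2}$. Then $\nu_K$ has total mass $\varrho=r_i^{2-n}\to1$, and the last condition in (\ref{hyp}) becomes
\begin{equation}\label{hyp2}
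A(g)\geq\varrho^\kappa(A_S-\mu).
\end{equation}
With $K$ and $\chi$ from Lemma \ref{annulus}, define
$$
W=G_K-\Gamma,\qquad\tilde W=\chi^2W,\qquad\tilde h=\chi^2h,\qquad b=\int_{\{|x|>1\}}\chi^2\,d\nu_K .
$$
The number $b$ measures the flux that enters away from the main black hole. The measure $\chi^2\nu_K$ vanishes on $\cA_4$. By (\ref{fluxlimit}) it converges to a probability measure on a sphere of radius less than $1$, so $b\to0$.

\begin{lem}\label{energyW}
$\|\tilde W\|^2_{W^{1,2}(\cA_3)}\leq C\mu$ and $\int_{\{|x|>1\}}\chi^2|\nabla W|^2\leq C(\mu+b)$.
\end{lem}
\begin{proof}
On $\{|x|>\frac14\}$ the function $W$ is bounded and $\nabla\Gamma\in L^n$, so
\begin{equation}\label{hGamma}
\int_{\Omega\cap\{|x|>1/4\}}|h|^2|\nabla\Gamma|^2\leq C\mu .
\end{equation}
Let $0\leq\zeta\leq1$ be smooth, supported in $\{|x|>\frac14\}$ and constant near infinity. Apply (\ref{flux}) to $\zeta^2\chi^2W$, and subtract the Euclidean equation $\Delta\Gamma=0$ tested with the same function. With (\ref{hGamma}) we get
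$$
\int\zeta^2\chi^2|\nabla W|^2\leq C\mu+C\int|\nabla\zeta|^2\chi^2W^2+C\int\zeta^2\chi^2\,d\nu_K .
$$
First take $\zeta$ supported in $\cA_4$ and equal to $1$ on $\cA_3$. Then take $\zeta=1$ on $\{|x|\geq1\}$. In both cases Lemma \ref{annulus} bounds the middle term by $C\mu$.
\end{proof}

By the trace theorem,
\begin{equation}\label{trace}
\int_{\{|x|=1\}}\big(\tilde W^2+|\tilde h|^2+(1-\chi^2)^2\big)\leq C\mu .
\end{equation}
So the first order terms in the area of $\{|x|=1\}$ have size $\sqrt\mu$. To bound $b$ linearly we have to compute them exactly. Let $\overline W$ be the mean of $\tilde W$ on the unit sphere. Let $\alpha(\rho)$ and $(n-1)\beta(\rho)$ be the means on $\{|x|=\rho\}$ of the radial component and of the tangential trace of $\tilde h$.

\begin{lem}\label{cancel}
For some $b'\in[b/2,b]$,
$$
\overline W+\frac{n-2}2\beta(1)=\varrho-1-b'+O(\mu+\sqrt{\mu b}).
$$
\end{lem}
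\begin{proof}
Put $\varphi=\min(1,\Gamma)$, and apply (\ref{flux}) to $\chi^2(1-\varphi)$. The right side is $(n-2)\omega(b'-\varrho)$, where $b'=\int\chi^2(1-\varphi)\,d\nu_K\in[b/2,b]$. On the left we write $G_K=\Gamma+W$ and expand in $h$. On $\{|x|>1\}$, the integrals of
$$
|\nabla\chi||\nabla\Gamma|,\quad(1-\chi^2)|\nabla\Gamma|^2,\quad\chi^2|h|^2|\nabla\Gamma|^2,\quad\chi|\nabla\chi||\nabla W|,\quad\chi^2|h||\nabla\Gamma||\nabla W|
$$
are $O(\mu+\sqrt{\mu b})$, by Lemma \ref{energyW}, (\ref{hGamma}) and $|\{\chi<1\}|\leq C\mu$. Hence, up to an error of this size,
$$
(n-2)\omega(\varrho-b')=\int_{\{|x|>1\}}\Big(|\nabla\Gamma|^2\big(1+\tfrac12\tr\tilde h-\tilde h(\partial_r,\partial_r)\big)+\nabla\tilde W\cdot\nabla\Gamma\Big)dx .
$$
Integrating the last term by parts gives
\begin{equation}\label{first}
\varrho-b'=1+\overline W+\frac{n-2}2\int_1^\infty\big((n-1)\beta-\alpha\big)\rho^{1-n}\,d\rho+O(\mu+\sqrt{\mu b}).
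\end{equation}

Next, on $\Omega$ we have
$$
R_{\hat g}=\dv\big(\dv h-\nabla\tr h+O(|h||\partial h|)\big)+O(|\partial h|^2),
$$
with Euclidean operators. Multiply by $\chi^2\varphi^2$ and integrate. Proposition \ref{coords} and (\ref{hGamma}) give
$$
\int\nabla(\varphi^2)\cdot(\dv\tilde h-\nabla\tr\tilde h)\,dx=O(\mu).
$$
The radial component of $\dv\tilde h-\nabla\tr\tilde h$ has mean $(n-1)\big(\frac{\alpha-\beta}\rho-\beta'\big)$. So $\int_1^\infty(\alpha-\beta-\rho\beta')\rho^{1-n}d\rho=O(\mu)$. The integral in (\ref{first}) is therefore
$$
-\int_1^\infty(\rho^{2-n}\beta)'\,d\rho+O(\mu)=\beta(1)+O(\mu).\qedhere
$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{core}]
Let $0\leq\zeta\leq1$ be smooth, equal to $1$ on $\{|x|\geq1\}$ and to $0$ on $B_{1/2}$. Put
$$
w=1-\chi^2+|\tilde h|+\zeta|\tilde W| .
$$
By Lemma \ref{energyW}, $\int|\nabla w|^2\leq C(\mu+b)$. Lemma \ref{coarea} gives $t\in(\frac14,\frac12)$ with $\cH^{n-1}(\{w=t\})\leq C(\mu+b)^\kappa$.

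On $\{|x|\geq1,\ w\leq\frac12\}$ we have $\chi^2\geq\frac12$ and $|W|\leq1$. Since $K\geq3$, it follows that $G=\Gamma+W\leq2$ there. So the boundary of $\{|x|\geq1,\ w\leq t\}$ separates the two ends of $N$. Its part in $\{w=t\}$ has $g$-area at most $C(\mu+b)^\kappa$. On its part in the unit sphere, (\ref{G}) shows that the ratio of the $g$-area element to the Euclidean one is at most
$$
4^\kappa\Big(1+\kappa\tilde W+\tfrac12\tr_{S^{n-1}}\tilde h+C\big(\tilde W^2+|\tilde h|^2+(1-\chi^2)^2\big)\Big).
$$
For large $C$ this expression is nonnegative on the whole sphere. By (\ref{trace}) and Lemma \ref{cancel},
\begin{align*}
A(g)&\leq A_S\Big(1+\kappa\big(\overline W+\tfrac{n-2}2\beta(1)\big)\Big)+C\mu+Cb^\kappa\\
&\leq A_S\big(1+\kappa(\varrho-1)-\tfrac\kappa2b\big)+C(\mu+\sqrt{\mu b}+b^\kappa).
\end{align*}
Since $1+\kappa(\varrho-1)\leq\varrho^\kappa$, $\kappa>1$ and $b\to0$, we conclude that
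$$
A(g)\leq\varrho^\kappa A_S-\tfrac14A_Sb+C\mu .
$$
This is the asserted upper bound for the area. Together with (\ref{hyp2}) it gives $b\leq C\mu$, and so $\int|\nabla w|^2\leq C\mu$.

Let $\Psi=\Phi^{-1}$. By (\ref{G}), $|\Psi^*g-g_S|+|G\circ\Psi-\Gamma|\leq Cw$ on $\{|x|\geq1,\ w\leq\frac12\}$. Lemma \ref{cancel} and (\ref{trace}) give $|\varrho-1|\leq C\sqrt\mu$. So undoing the scaling of $g$ adds an error of at most $C\sqrt\mu$.
\end{proof}

From now on $C$ again depends only on $n$.

\begin{proof}[Proof of Theorem \ref{penrose}]
Suppose that $\cP_*<1$. By Lemma \ref{crude}, we can apply Proposition \ref{flow} with $t=1$ and $\theta\to0$. After Lemma \ref{approx} and a scaling, we get symmetric manifolds with $c=2$, $m\to2$ and $\cP\to\cP_*$. Then $A\to A_S\cP_*^{-\kappa}>A_S$, contrary to Proposition \ref{core}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $t=\varepsilon/C_1$ for a large constant $C_1(n)$, and let $\theta=\delta/t$. If the constant in the hypothesis on $\delta$ is large enough, then $\theta\leq t^2$. Since $\cP_*=1$ and $1+\delta<e^{2\theta t}$, Proposition \ref{flow} applies. Follow it by Lemma \ref{approx}, and scale so that the capacity is $2$. The scale factor is $1+O(t)$. We obtain a symmetric manifold $(M',g')$ with $M'\subset M$ and
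$$
|g'-g|_g\leq Ct,\qquad c(g')=2\leq m(g')\leq2+C\theta,\qquad\cP(g')\leq e^{2\delta}.
$$
So (\ref{hyp}) holds with $\mu=C\theta\leq Ct^2$. Let $w$ and $\Psi$ be given by Proposition \ref{core}.

Mollify $w$ to a function $w'$ with $|w'-w|<t/4$. This does not increase the energy. By Lemma \ref{coarea} and Sard's theorem, $w'$ has a regular value $a\in(t/2,t)$ such that $Z=\{w'>a\}$ satisfies
$$
|\partial Z|\leq C(\mu/t^2)^\kappa\leq C(\delta/t^3)^\kappa .
$$
On $\{|x|\geq1+\varepsilon\}\setminus Z$ we have $w<2t$. Hence $G\circ\Psi\leq(1+\varepsilon)^{2-n}+Ct<1$ if $C_1$ is large, so $\Psi$ maps this set into $M'$. On it, $|\Psi^*g-g_S|_{g_S}\leq Ct\leq\varepsilon$.
\end{proof}

A small and distant second black hole shows that the rate is optimal.

\begin{prop}\label{sharp}
There is $c_0(n)>0$ such that for every $\delta\in(0,1)$ some admissible manifold with $A(g)=A_S$ and $\cP(g)\leq1+\delta$ has the following property. If $\varepsilon\leq\frac12$ and $\Psi$ is an embedding as in Theorem \ref{main} with $|\Psi^*g-g_S|_{g_S}\leq\varepsilon$, then $|\partial Z|\geq c_0\delta^\kappa$.
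\end{prop}
\begin{proof}
For $|y|$ large, consider the scalar flat metric
$$
g=\big(1+|x|^{2-n}+\delta|x-y|^{2-n}\big)^{\frac4{n-2}}g_E\quad\text{on }\big\{|x|\geq\tfrac12,\ |x-y|\geq\tfrac12\delta^{\frac1{n-2}}\big\}.
$$
It is admissible and has mass $2+2\delta$. A separating set meets every ray from $0$ and every ray from $y$. Radial projection from $0$ gives $A(g)\geq A_S$, so $\cP(g)\leq1+\delta$. By Theorem \ref{penrose}, the scaling that makes $A(g)=A_S$ is bounded, and it only affects the constants below.

We may assume that $|\partial Z|\leq1$. Let $Y$ be the domain of $\Psi$. The set $\Psi(\partial Y)$ is separating and has area at most $C$. So the rays from $y$ that meet it outside $B(y,|y|/3)$ fill a solid angle at most $C|y|^{1-n}$. By radial projection from $y$, its area inside this ball is at least $\delta^\kappa/C$. Likewise its area inside $B(0,|y|/3)$ is at least $1/C$.

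Let $0\leq f\leq1$ equal $1$ on the first ball and $0$ on the second, with $|\nabla f|\leq C/|y|$. Extend $f\circ\Psi$ by zero over $Z$. Its total variation on $\{1+\varepsilon<|x|<3\}$ is at most $|\partial Z|+C/|y|$. By the Poincar\'e and trace inequalities in $BV$, for some constant $a$,
$$
C(|\partial Z|+|y|^{-1})\geq\int_{\{|x|=1+\varepsilon\}}|f\circ\Psi-a|\geq\delta^\kappa/C-C|\partial Z| .
$$
It remains to take $|y|$ much larger than $\delta^{-\kappa}$.
\end{proof}

\section{Measured Gromov-Hausdorff convergence}\label{GH}

The last step is an excision in the spirit of \cite{DS25,Don24}. As in \cite{Don22}, it uses the fact that most segments miss a hypersurface of small area.

\begin{proof}[Proof of Theorem \ref{main-GH}]
Choose positive $\delta_i\to0$ with $\cP(g_i)\leq1+\delta_i$, and apply Theorem \ref{main} with $\varepsilon_i=\delta_i^{1/4}$. Then $|\partial Z_i|\to0$, and $|Z_i|\to0$ by the isoperimetric inequality. Put $Y_i=\{|x|>1+\varepsilon_i\}\setminus\overline{Z_i}$.

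Fix a small $s>0$. Using a sufficiently fine net, choose a finite connected graph in $\{|x|>1\}$, with straight edges shorter than $s$, such that:
\begin{enumerate}
\item every point of $\{1<|x|\leq2/s\}$ is joined to a vertex by a segment in $\{|x|>1\}$ shorter than $s$;
\item the $g_S$-distance between two vertices along the graph exceeds their distance in $M_S$ by less than $s$.
\end{enumerate}
Attach an outward ray at a vertex in $\{|x|>1/s\}$.

The rays from a point $p$ that meet $\partial Z_i$ fill a solid angle at most $\int_{\partial Z_i}|z-p|^{1-n}dA(z)$. As a function of $p$, this tends to $0$ in $L^1_{loc}$. So we can move the vertices and the direction of the ray by $o(1)$ to obtain a graph $\mathcal G_i\subset Y_i$ for which this solid angle tends to $0$ at every vertex.

Let $d_i:Y_i\to[0,\infty]$ be the Euclidean length distance within $Y_i$ from the set $\mathcal G_i\cup(Y_i\cap\{|x|>1/s\})$. It is locally $1$-Lipschitz where finite. By (1) and the choice of the vertices, $|\{d_i>s\}|\to0$. The co-area formula gives $t_i\in(s,2s)$ with $\cH^{n-1}(\{d_i=t_i\})\to0$. Let $Y_i'$ be the component of $\{d_i<t_i\}$ containing $\mathcal G_i$. It contains a neighborhood of infinity, and
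$$
\partial Y_i'\subset\{|x|=1+\varepsilon_i\}\cup\partial Z_i\cup\{d_i=t_i\}.
$$
Every point of $\{d_i<t_i\}\cap B_{1/(2s)}$ is joined to $\mathcal G_i$ within $\{d_i<t_i\}$ by a path shorter than $2s$. Hence $|M_S\cap B_{1/(2s)}\setminus Y_i'|\to0$. By (2), on $Y_i'\cap B_{1/(2s)}$ the length metric of $(Y_i',g_S)$ differs from the distance of $M_S$ by at most $Cs+o(1)$.

Now let $s=s_i\to0$ slowly, and put $E_i=\Psi_i(Y_i')$. Since $|\Psi_i^*g_i-g_S|_{g_S}\leq\varepsilon_i$, the maps $\Psi_i^{-1}$ give the asserted convergence, for any base points whose preimages converge in $M_S$. Let $\Sigma_i$ be the image of $\partial Y_i'\cap\{|x|=1+\varepsilon_i\}$, and let $\Sigma_i'$ be the rest of $\partial E_i$. The area of $\Sigma_i'$ tends to $0$, and that of $\Sigma_i$ is at most $A_S+o(1)$. Since $\partial E_i$ is separating, the two areas add up to at least $A_S$. So the area of $\Sigma_i$ tends to $A_S$.
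\end{proof}

\end{document}
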